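\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\bS}{\mathbf S}
\newcommand{\bK}{\mathbf K}
\newcommand{\bj}{\mathbf j}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[An Alexandrov theorem in $\HH^2$]{On closed hypersurfaces of constant horizontal mean curvature in the second Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Pansu spheres are the only closed connected embedded hypersurfaces of constant horizontal mean curvature in the five-dimensional Heisenberg group. No stability, symmetry or umbilicity is assumed. The proof rests on a sharp inequality of Heintze--Karcher type, which we obtain from the level sets of a quasilinear Dirichlet problem.
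\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed hypersurface bounding a domain $\Omega$ of the \emph{Heisenberg group} $\HH^n=\mathbb C^n\times\mathbb R$. It is critical for the horizontal perimeter $\mathcal P$ under a volume constraint exactly when its \emph{horizontal mean curvature} $H$ is constant away from the \emph{characteristic set}, the set where the tangent space is horizontal. The basic example, with $H=2n$, is
\[
\Big\{(z,\tau):\ |z|\le1,\quad 2|\tau|=\arccos|z|+|z|\sqrt{1-|z|^2}\Big\}.
\]
Its images under left translations and dilations are the \emph{Pansu spheres} \cite{Pa}. In Euclidean space, Alexandrov's theorem \cite{Al} says that round spheres are the only closed connected embedded hypersurfaces of constant mean curvature. The \emph{Alexandrov problem} in $\HH^n$ asks whether Pansu spheres are characterized in the same way.

Ritor\'e and Rosales \cite{RR2} settled the case $n=1$, in which the surfaces are ruled by geodesics. For $n\ge2$ there is no such ruling, and the question was raised by Cheng, Chiu, Hwang and Yang \cite{CCHY}. The answer is known for rotationally symmetric and for umbilic hypersurfaces \cite{RR1,CCHY,CLL}. Chen, Kao and Lien recently obtained it for stable hypersurfaces \cite{CKL1}, and they proved Pansu's isoperimetric conjecture \cite{CKL2}. These results do not cover unstable hypersurfaces without symmetry. Moving planes are not available, since no hypersurface of $\HH^n$ is the mirror of an isometry.

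\subsection{Rigidity}
We solve the problem in the first open dimension. Pansu spheres are not $C^3$ at their poles, which explains the regularity assumption.

\begin{thm}[Alexandrov theorem]\label{main}
Let $\Sigma\subset\HH^2$ be a closed connected embedded hypersurface of class $C^{2,\alpha}$, $\alpha>0$, which is smooth away from its characteristic set. If $H$ is constant, then $\Sigma$ is a Pansu sphere.
\end{thm}

Our auxiliary functions are tuned to $n=2$, and we make no claim for $n\ge3$.

\subsection{A volume inequality}
Put $f(t)=1+t\arctan t$. Let $a$ be the vertical component of the outer normal divided by the length of its horizontal component.

\begin{thm}[Volume inequality]\label{vol}
There is a continuous function $\mathsf G$ on $[3,\infty)\times\mathbb R$, nonincreasing in its first variable, with
\begin{equation}\label{Gexp}
\mathsf G(H,a)=5-f(a)(H-4)+O\big((H-4)^2\big)\quad\text{locally uniformly in }a,
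\end{equation}
such that every bounded $C^{2,\alpha}$ domain $\Omega\subset\HH^2$ with $H\ge3$ satisfies
\[
24\,|\Omega|\le\int_{\partial\Omega}\mathsf G(H,a)\,d\mathcal P .
\]
In particular, $H\ge4$ implies $24|\Omega|\le5\mathcal P(\partial\Omega)$.
\end{thm}

When $H=4$, the Minkowski formula gives equality. So $\Sigma$ is a minimizer for this inequality, and its Euler--Lagrange equation yields Theorem \ref{main}.

\subsection{The level-set method}
Combining a volume inequality with the Minkowski formula goes back to Reilly \cite{Re} and Ros \cite{Ro}. A difficulty here is that the shape operator of the Pansu sphere has eigenvalues $1,1,2$, so it does not minimize the norm among operators of the same trace. We compensate for this with divergence identities that use the bracket of two horizontal tangent directions.

We sweep out $\Omega$ by the level sets of a function $U$, and build from $U$ a vector field $\Phi$ with $\dive\Phi\ge24$ whose boundary flux is at most $\int\mathsf G\,d\mathcal P$. The equation for $U$ is an elliptic regularization of a curvature flow, in the spirit of \cite{ES,Il} and, for Carnot groups, \cite{CC}. The function $f$, which is the normal speed of the Pansu sphere under dilation, is also the test function in \cite{CKL1}. We use the centre map of that paper in our last step.

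Section \ref{tools} collects the geometric identities. Section \ref{flux} computes $\dive\Phi$, and Section \ref{pos} chooses the free functions so that it has the right sign. The Dirichlet problem is solved in Section \ref{exist}, and the theorems are proved in Section \ref{proofs}.

\section{Calculus on level sets in $\HH^2$}\label{tools}

\subsection{Preliminaries}
The group law is $(z,\tau)(z',\tau')=(z+z',\tau+\tau'+\la Jz,z'\ra)$, where $J$ is multiplication by $i$. Let $T=\partial_\tau$, and let $\nabla$ be the flat connection for which left-invariant fields are parallel. Horizontal fields satisfy
\begin{equation}\label{br}
[Y,Y']=\nabla_YY'-\nabla_{Y'}Y+2\la JY,Y'\ra T .
\end{equation}
For a smooth function $U$ with $\rho=|\nabla_HU|>0$, set
\[
\nu=\nabla_HU/\rho,\qquad a=TU/\rho,\qquad Z=J\nu,\qquad V=T-a\nu,\qquad H=\dive\nu .
\]
Complete $\nu,Z$ to a horizontal orthonormal frame by $e,Je$. Then $Z,e,Je,V$ span the tangent space of a level set. A prime on a vector denotes its projection on the span of $e,Je$, and a subscript $Z$ denotes its component along $Z$. We write $D$ for the gradient along $Z,e,Je$.

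By \eqref{br}, $\nabla_Y\nu=SY+aJY'$ for horizontal tangent $Y$, where $S$ is symmetric with trace $H$. Also
\begin{equation}\label{nu}
\nabla_\nu\nu=D\log\rho+2aZ,\qquad \nabla_T\nu=Da+aD\log\rho,\qquad \nu a=V\log\rho .
\end{equation}
Put $l=\la SZ,Z\ra$ and $j=(SZ)'$. Write the block of $S$ on $e,Je$ as $K\,\mathrm{Id}+S^\circ$ with $S^\circ$ traceless. Finally set
\[
W=KZ-\tfrac12j,\qquad Q=|S|^2+6a^2-4Za .
\]
For $Y$ tangent to the level sets, $\Div Y=\rho^{-1}\dive(\rho Y)$ is the divergence on a level set with respect to $d\mathcal P$. Let $\Delta=\Div D$.

\subsection{Divergence identities}
The next lemma gathers Codazzi-type equations and the Jacobi equations; compare \cite{CCHY,CKL1}.

\begin{lem}\label{ids}
For every one-form $\beta$,
\begin{gather}
\Div Z=-4a,\qquad \Div V=\Div W=-aH,\label{i1}\\
\Div\big(\beta(Je)e-\beta(e)Je\big)=d\beta(e,Je)+2\beta(V-W),\label{i2}\\
\tfrac12\Div(Jj)=K(l-K)+\tfrac12\big(|S^\circ|^2-|j|^2\big)+a^2-Za,\label{i3}\\
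\rho^{-1}\nu H=-(\Delta+Q)\rho^{-1},\qquad VH=(\Delta+Q)a.\label{i4}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{nu}, for horizontal tangent $Y$ the quantity $\Div Y$ is the trace of $\nabla Y$ over $Z,e,Je$ minus $2aY_Z$. This gives $\Div Z$. The last formula of \eqref{nu} gives $\Div V$.

Let $\varpi(Y)=\la\nabla_Ye,Je\ra$. Then
\begin{gather*}
[e,Je]=2V-2KZ-\varpi(e)e-\varpi(Je)Je,\\
\Div e=\varpi(Je)+\la j,Je\ra,\qquad \Div Je=-\varpi(e)-\la j,e\ra,
\end{gather*}
and \eqref{i2} follows. Integrating \eqref{i2} for the differential of a compactly supported function gives $\Div W=\Div V$.

For \eqref{i3}, apply \eqref{i2} to $\beta(Y)=\la\nabla_Y\nu,Z\ra$. For this form
\[
d\beta(e,Je)=2K^2-|S^\circ|^2+2a^2,\qquad\beta(V)=Za-2a^2,\qquad 2\beta(W)=2Kl-|j|^2 .
\]
Commuting derivatives gives $\nu H=\dive\nabla_\nu\nu-(|S|^2-2a^2)+2\la Z,\nabla_T\nu\ra$ and $TH=\dive\nabla_T\nu$. Inserting \eqref{nu} yields \eqref{i4}.
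\end{proof}

\subsection{The function $f$}
Write $t=\tan\theta$ and
\[
c=\cos^2\theta,\qquad X=\sin^2\theta,\qquad\sigma=\sin\theta\cos\theta,\qquad q=c/f\in(0,1].
\]
Then $f'=\theta+\sigma=f\sigma+\theta c$, $f''=2c^2$ and $tf'=f-c$. Our estimates are symmetric in $\theta$, so we take $\theta\ge0$. We use the elementary bounds
\begin{gather*}
f\ge1+X/\sqrt c,\qquad f^{-2}\le c,\qquad fc\le1-X^2/3,\qquad f-c\ge2\theta^2,\\
\theta c\le\sigma\le\theta\le f\sigma\le f'\le f\sigma(1+1/f).
\end{gather*}
The fourth is Wilker's inequality. They imply
\begin{equation}\label{th}
\begin{gathered}
f+c\ge2,\qquad 4\theta^2\le f^2(1-q^2),\qquad X\le1-q,\qquad 2X\le f(1-q),\\
1/f\le q^{1/3}\le\tfrac12+\tfrac35q,\qquad c(2f-1)^2\le\tfrac{32}{27}f^2,\\
X\le\tfrac5{16}f,\qquad X\le\tfrac4{27}f^3,\qquad21X\le5.2f+3 .
\end{gathered}
\end{equation}

\section{Definition of the flux}\label{flux}

\subsection{A general identity}
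A \emph{profile} consists of functions $\chi>0$, $r>0$, $\mu$ and $\Psi$ of a variable $v\in\mathbb R$. A dot denotes $\partial_v$ at fixed $\theta$. Put $A=e^v$, $t=ra$ and
\begin{gather*}
w=\chi f(t),\qquad\cA=Af(t),\qquad\cB=\mu\cA+\Psi,\\
b=\dot r/r,\qquad\gamma=-\dot\chi/\chi,\qquad\Lambda=A\chi/r^2 .
\end{gather*}
We shall always have $0\le b\le\frac12$ and $\inf(\gamma-b)>0$. So $w$ decreases from $\infty$ to $0$ as $v$ increases with $a$ fixed. We extend these functions to a radius $R>0$ by dilation: replace $a$ by $Ra$, and multiply $\cA,\cB,\mu,\Psi$ by $R^2,R,R^{-1},R$ respectively. Subscripts $a$ and $v$ denote partial derivatives in the variables $(R,v,a)$.

Let $R=R(U)$ satisfy $dR/dU=\vartheta R^{-4}$ with $0\le\vartheta\le1$. At each point we determine $v$ by $w=R^4/\rho$. Set
\begin{gather*}
\tilde H=\cB_v/\cA_v,\qquad\delta=H-\tilde H,\qquad\Gamma=\cA w_a,\\
\beta=\Gamma\dot\mu\,dv-(\tilde H-\mu)\,w\,d\cA_a .
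\end{gather*}
Let $\cB_R$ be the derivative of $\cB$ in $R$ at fixed $\cA$ and $a$. For a tangent field $Y_0$, define
\[
\Phi=(\cB-\cA H)\nu+\frac1w\Big[\Gamma\big(Da-(H-\mu)V\big)-\cA Dw-\tfrac12\big(\beta(Je)e-\beta(e)Je\big)+Y_0\Big].
\]

\begin{prop}\label{div}
Put $\mathcal G=\la D\Gamma,Da\ra-\la D\cA,Dw\ra$. Then
\begin{equation}\label{divPhi}
\begin{aligned}
w\dive\Phi={}&-\delta\,(w\,\nu\cA+V\Gamma)+\vartheta\cB_R+\Psi Hw+\cA(w-aw_a)(Q-H^2+\mu H)\\
&+\mathcal G+\beta(W)-\tfrac12d\beta(e,Je)+\Div Y_0 .
\end{aligned}
\end{equation}
This remains true if $f$ is replaced by another positive function of $(v,t)$.
\end{prop}

\begin{proof}
We have $w\,\nu R=\vartheta$, $w\,\nu a=-Vw$ and $w\,\nu H=-(\Delta+Q)w$. So the first term of $\Phi$ contributes
\[
-\delta w\,\nu\cA+\vartheta\cB_R+(\tilde H-\mu)\cA_aVw+\cA(\Delta+Q)w+(\cB-\cA H)Hw .
\]
By \eqref{i1} and \eqref{i4}, the next two terms contribute
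\[
\mathcal G-\cA\Delta w-a\Gamma(Q-H^2+\mu H)-(H-\mu)V\Gamma+\Gamma V\mu .
\]
Since $\Gamma=\cA_aw$, the derivatives along $V$ add up to $\beta(V)-\delta V\Gamma$. Now apply \eqref{i2}.
\end{proof}

\subsection{The reduced integrand}
Let $I$ be the right side of \eqref{divPhi} minus $24w$, evaluated with $R=\vartheta=1$ and $H=\tilde H$. Use the scaled variables
\[
\bS=rS,\quad \bK=rK,\quad\bj=rj,\quad P=r^2cDa,\quad g=rDv,\quad\Theta=rD\theta=P+b\sigma g,
\]
and put
\[
N=f+b(f-c),\quad M=\gamma f-b(f-c),\quad h=r\tilde H,\quad d=h-r\mu=\frac{r(\dot\mu f+\dot\Psi/A)}N .
\]
Homogeneity gives $\cB_R=\Psi-\mu Af-Ad(3f-c)/r$. Moreover $\beta=A\chi(\beta_1dv+\beta_2d\theta)$ and $d\beta=2A\chi a_4\,dv\wedge d\theta$, where
\[
\beta_1=ff'\big(r\dot\mu-(1+b)d\big),\qquad\beta_2=-2fcd,\qquad 2a_4=(1-\gamma)\beta_2+\dot\beta_2-\partial_\theta\beta_1 .
\]
Therefore
\begin{equation}\label{I}
\begin{aligned}
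I={}&\cB_R+\chi f(\Psi\tilde H-24)+\Lambda f\big[2|P|^2-4P_Z+6X+c|\bS|^2-chd\big]+\Div Y_0\\
&+\Lambda\big[b(f'+2f\sigma)\la P,g\ra+NM|g|^2+\la\beta_1g+\beta_2\Theta,rW\ra-a_4\la Jg',P'\ra\big].
\end{aligned}
\end{equation}

We take
\[
Y_0=rkZ+2\tilde k(W-\kappa Z)-\tfrac12\zeta r^2c\,Jj,
\]
where $k,\tilde k$ depend on $(v,\theta)$ and $\kappa,\zeta$ depend on $v$. Put $u=2(\bK-r\kappa)$. Lemma \ref{ids} gives
\begin{equation}\label{Y0}
\begin{aligned}
\Div Y_0={}&k_\theta\Theta_Z+(\dot k+bk)g_Z-4tk\\
&+r^{-2}\big[\la\tilde k_\theta\Theta+\dot{\tilde k}g,\,uZ-\bj\ra-2t(h-4r\kappa)\tilde k-2r\dot\kappa\tilde kg_Z\big]\\
&+\zeta\big[P_Z-X+c\bK(3\bK-h)+\tfrac c2(|\bj|^2-|\bS^\circ|^2)\big]\\
&+\big\la\zeta\sigma\Theta-\tfrac c2(\dot\zeta+2b\zeta)g,\,J\bj\big\ra .
\end{aligned}
\end{equation}
Thus $I$ is a quadratic polynomial in $(P,\bS,g)$ on the hyperplane $\operatorname{tr}\bS=h$.

\section{Positivity}\label{pos}

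\begin{prop}\label{key}
There are a profile and functions $k,\tilde k,\kappa,\zeta$ such that $I\ge0$ for all $v$ and $\theta$, and such that the quadratic part of $I$ is at least $c_0\Lambda(f|P|^2+fc|\bS|^2+f^2|g|^2)$ for a constant $c_0>0$.
\end{prop}

We give the profile on three ranges of $v$. The Pansu sphere corresponds to $v=0$. The functions $\chi,r,b,\mu,\Psi,\tilde H,k,\tilde k,\zeta$ will be continuous and piecewise smooth.

\subsection{A normal form}
On the first two ranges, with $\lambda=\zeta/\Lambda$ and a suitable shift $p$ of $P$, formulas \eqref{I} and \eqref{Y0} give
\[
I/\Lambda=c(f-\lambda/2)|\bS^\circ|^2+I'+I'',
\]
where
\begin{align*}
I'={}&2f|p'|^2+c(2f+\tfrac\lambda2)|\bj|^2+\la\lambda\sigma J\bj-ca_1\bj,p'\ra+G|g'|^2\\
&-\la g',a_2\bj+a_3J\bj\ra-a_4\la Jg',p'\ra,\\
I''={}&2fp_Z^2+c(\tfrac32f+\tfrac34\lambda)u^2+ca_1up_Z+Gg_Z^2+a_2ug_Z\\
&+\ell_1p_Z+\ell_2u+\ell_3g_Z+\ell_0 .
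\end{align*}

\begin{lem}\label{nf}
Suppose that $0\le\lambda\le2$ and $ca_1^2\le\frac{32}{27}f^2$, or that $0\le\lambda\le1$ and $ca_1^2\le\frac85f^2$. Then $I'$ is positive definite if
\begin{equation}\label{Hp}
\frac{9a_4^2}{56fG}+\frac{2(a_2^2+a_3^2)}{c(8f+2\lambda)G}<1 .
\end{equation}
Moreover, with $L=c(5.2f+3\lambda)$ and $\ell=\ell_2-ca_1\ell_1/(4f)$,
\begin{equation}\label{Zp}
I''\ge\ell_0-\frac{\ell_1^2}{8f}+\frac L4u^2+a_2ug_Z+Gg_Z^2+\ell u+\ell_3g_Z .
\end{equation}
\end{lem}

\begin{proof}
In both cases $9(ca_1^2+\lambda^2X)\le f(16f+4\lambda)$. So the $(p',\bj)$ cross term is bounded by $2/9$ of the first square plus $1/2$ of the second. Minimizing what remains in $p'$ and $\bj$ gives \eqref{Hp}. For \eqref{Zp}, minimize in $p_Z$.
\end{proof}

\subsection{The range $v\le0$}
Put $x=e^{v/2}=1-s$, so that the dot is $-\frac x2\partial_s$. Let
\[
E=1+2s+3s^2,\qquad y=sE,\qquad\eta=s^2+\tfrac23s^3+\tfrac12s^4-\tfrac65s^5,
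\]
and choose
\[
r^2=x^2E,\qquad\iota:=1/\chi=r^2(1-s/8),\qquad\mu=4,\qquad\Psi=5-\eta .
\]
Then $\dot\Psi=Ay$, $b=3s^2/E$ and $\gamma=2b+x/(16-2s)\le1$. Also $fd=r\omega y$, where $\omega=f/N=1/(1+b(1-q))$. Take $\kappa=\zeta=1$ and
\[
k=-\big(A+\chi(1+\eta)-\Lambda\big)\theta,\qquad\tilde k=A\chi r\Big(f\sigma+y\int_0^\theta c\,\omega\,d\theta\Big).
\]
Thus $\lambda=E\iota\le(xE)^2<1.91$.

Let $p=\Theta-Z-b\varsigma g$, where $\varsigma=(2f\sigma-f')/(4f)\in[0,\sigma(1-q)/4]$. Introduce the following functions of $s$:
\begin{gather*}
\Pi=E(1+\eta)-1-\lambda(1-A),\qquad\Pi_1=2r^2y,\\
\alpha=r(\gamma y-\dot y),\qquad g_0=(\gamma-b)(1+b),\\
C=\Psi-A(2+3\iota),\qquad C_0=C-Ay,\qquad C_1=C-\iota(r^2-A),\\
C_2=\eta(5+\iota)+5(1-A)(1-\iota),\\
m_0=(1+b)(1-r^2\iota)+(\gamma-b)\big(E(1+\eta)-1\big),\\
m_1=b(\lambda-1)+(1+2b)r^2y+\tfrac b4(\Pi+\Pi_1).
\end{gather*}
Substitution in \eqref{I} and \eqref{Y0} gives
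\begin{align*}
G&=NM-b^2(f'+2f\sigma)^2/(8f),\qquad a_1=r(2f-1),\qquad a_3=\lambda b(c-\sigma\varsigma),\\
a_2&=r(1-\gamma+b)f\sigma-\int_0^\theta a_4\,d\theta+b\varsigma ca_1,\\
a_4&=c\,\omega\alpha-ry\omega^2\Big[c(1-q)|\dot b|+b(1+b)\frac{f'(f'+2f\sigma)}{2f^2}\Big],\\
\ell_1&=-(\Pi+c\,\omega\Pi_1),\qquad\ell_2=cr\Big[\lambda-1-\omega y\Big(2+\frac\lambda{2f}\Big)\Big],\\
\ell_3&=m_0\theta-2b\theta c+b(3-\lambda)\sigma-r^2y(\sigma+bq\omega f')+b\varsigma\ell_1,\\
\ell_0&\ge E\big[\omega y\big((1-q)C_0+qC_1\big)-C_2\big]+(1-r^2)(5-6fc+\lambda c).
\end{align*}
The last line uses only $2\int_0^\theta c\,\omega\,d\theta\le f'$. The choice of $k$ cancels the terms of $\ell_0$ that are proportional to $f$.

To eliminate $\theta$, set
\begin{gather*}
z_*=(1-r^2)\Big(\lambda-1-\frac{\lambda^2}8\Big),\qquad z_0=E\Big(\frac{yC_0}{1+b}-C_2\Big)+z_*,\\
z_e=E(yC_1-C_2)+z_*,\qquad z_1=\min\{z_e,\ (2z_e+z_0)/3\},\\
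e_0=\frac{\Pi^2}{16},\qquad e_1=\frac{(\Pi+\Pi_1)^2}8+\frac{\Pi^2}{80},\\
e_2=r^2\max\Big\{\frac{(2y+\lambda y/2+1-\lambda)^2}{5.2+3\lambda},\ \frac{(2y+1-\lambda)^2}{5.2},\ \frac{s^2}{30}\Big\},\\
m=\max\{m_0,\ m_0+b(3-\lambda)-r^2y,\ m_1-m_0\},\qquad e_3=\frac{m^2}{16g_0}.
\end{gather*}

\begin{lem}\label{num1}
We have
\begin{equation}\label{n1}
\begin{aligned}
&z_0\ge e_0+\tfrac{11}4e_3,&&z_1\ge e_1+3e_2+\tfrac{11}{20}e_3&&\text{for }0\le s\le\tfrac14,\\
&z_0\ge e_0+\tfrac{85}{48}e_3,&&z_1\ge e_1+2e_2+\tfrac{15}{16}e_3&&\text{for }\tfrac14\le s\le1.
\end{aligned}
\end{equation}
Also $\lambda\ge1$ on $[0,\frac14]$. On $[0,1]$ we have $\Pi\ge0$, $g_0\ge0.062$, and
\begin{gather}
\alpha^2\le5.7\gamma,\qquad r^2y^2\Big(|\dot b|+\frac{4b}{1+b}\Big)^2\le5.7\gamma,\qquad\frac{\lambda^2b^2}{8+2\lambda}\le\frac\gamma{25},\label{n2}\\
\frac\Pi2+\frac{\Pi_1}4+\lambda-1-\frac{2y}{1+b}\le\frac{2s}5,\label{n3}\\
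\frac{\sqrt5}4\Big(\frac\alpha2-r(1-\gamma+b)\Big)_++\frac\alpha{\sqrt{27}}\le\sqrt{1.04\,g_0}.\label{n4}
\end{gather}
\end{lem}

\begin{proof}
These are inequalities between explicit functions of one variable. We check them at nodes and bound the interpolation error. The table shows the two sides of \eqref{n1}, divided by $s^2$.
\[
\begin{array}{c|cc|cc||c|cc|cc}
s&z_0&\text{right}&z_1&\text{right}&s&z_0&\text{right}&z_1&\text{right}\\\hline
0&2.12&1.55&1.125&0.953&0.4&4.85&1.89&8.96&7.77\\
0.05&2.71&1.85&1.64&1.26&0.5&5.26&3.07&13.1&11.98\\
0.1&3.22&1.87&2.27&1.62&0.6&6.23&4.71&18.7&16.5\\
0.15&3.65&1.77&3.04&2.13&0.7&8.53&6.90&25.9&20.0\\
0.2&4.01&1.63&4.01&2.84&0.8&13.3&10.4&35.4&22.0\\
0.25&4.30&1.48&4.93&3.82&0.9&22.1&15.0&48.8&21.9\\
0.3&4.52&1.06&6.03&4.52&1&36.8&17.8&69.0&21.6
\end{array}
\]
A function with second derivative at most $M_2$ lies below its chord over an interval of length $\epsilon$ by at most $M_2\epsilon^2/8$. We apply this to $z_0/s^2$ and $z_e/s^2$. We also apply it to the quantities squared in $e_i/s^2$ and to their denominators, of which the right sides are convex functions. The second derivatives are bounded by expanding in powers of $2s-1$. For instance, $(z_0/s^2)''$ and $(z_e/s^2)''$ are at most $320$ on $[0,0.7]$. The resulting total errors are at most:
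\[
\begin{array}{c|cccccc}
&[0,.05]&[.05,.25]&[.25,.6]&[.6,.7]&[.7,.8]&[.8,1]\\\hline
z_0&0.3&0.3&0.7&0.7&1.4&2.5\\
z_1&0.16&0.3&1&1.3&4.2&4.2
\end{array}
\]
On each interval of the grid, the error is smaller than the margins at both ends.

For \eqref{n2}--\eqref{n4} we add the nodes $0.55$, $0.575$, $0.65$ and $0.75$, and divide \eqref{n3} by $s$. At the nodes, the five ratios of left side to right side are at most $0.97$, $0.81$, $0.93$, $0.97$ and $0.98$. The interpolation errors are again smaller than the margins. The bounds on $\lambda$, $\Pi$ and $g_0$ follow in the same way, using the Taylor expansions near $s=0$.
\end{proof}

We now prove Proposition \ref{key} for $v\le0$. Since $f'\le2f\sigma$ and $2b\le\gamma\le1$,
\[
G\ge NM-2b^2f^2q(1-q)\ge\max\{g_0f^2,\ \gamma f(f+c)/2\}.
\]
Using $X\omega^2\le(1+b)^{-2}$ and \eqref{n2}, we get $a_4\le c\alpha$ and $a_4^2\le5.7\gamma c^2$.

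Next we bound $a_2$. From the definition of $a_4$ in Section \ref{flux} and $(1+b)\omega\ge1$,
\[
-\int_0^\theta a_4\,d\theta\le\frac{rf'}2\Big(\frac{\dot y}{1+b}+y|\dot b|\Big).
\]
Here $y|\dot b|=b(1-s^2)$, and the bracket is nonpositive. Also $b\varsigma ca_1\le brf\sigma/5$. Hence
\[
\frac{a_2}{f\sigma}\le r\Big(1-\frac x{16}-\frac{3b}{10}-\frac{1+3s+5s^2-9s^3}{4(1+b)}\Big)\le\frac{11}{16}.
\]
Indeed, the bracket is at most $11/16$ for $s\le0.8$, and $r<1/2$ for $s\ge0.8$. In the other direction,
\[
-\frac{a_2}{f\sigma}\le\frac\alpha2\Big(1+\frac1f\Big)-r(1-\gamma+b).
\]

By \eqref{n2}, the terms of \eqref{Hp} containing $a_3$ and $a_4$ add up to at most $0.997q$. By \eqref{th} and $(f+1)^2\le\frac94f(f+c)$, the term containing $a_2$ is at most $0.96(1-q)$. So $I'$ is uniformly positive definite.

We turn to $I''$. By \eqref{th} and \eqref{n4}, the ratio $a_2^2/(LG)$ is at most $4/11$ for $s\le\frac14$ and at most $1/5$ for $s\ge\frac14$. Absorb $a_2ug_Z$ in \eqref{Zp} using $2/3$, respectively $1/2$, of $Lu^2/4$. This gives
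\[
I''\ge\ell_0-\frac{\ell_1^2}{8f}-n_2\frac{\ell^2}L-n_3\frac{\ell_3^2}{4G},
\]
where $(n_2,n_3)=(3,\frac{11}5)$ for $s\le\frac14$ and $(n_2,n_3)=(2,\frac53)$ for $s\ge\frac14$. We estimate the four terms.
\begin{itemize}
\item Since $5-6fc+\lambda c\ge\lambda-1-\lambda X+2X^2$ and $\frac23\le\omega\le1$, we have $\ell_0\ge(1-q)z_0+qz_1$.
\item By \eqref{th}, $\ell_1^2/(8f)\le(1-q)e_0+qe_1$.
\item By \eqref{n3}, $-(2y+\lambda y/(2f)+1-\lambda)\le\ell/(cr)\le2s/5$. Convexity in $1/f$ then gives $\ell^2/L\le qe_2$.
\item We have $|\ell_3|\le m\theta$, so $\ell_3^2/(4G)\le(1-q^2)e_3$.
\end{itemize}
Bound $1-q^2$ by $\frac54-q$ for $s\le\frac14$, and by $\frac{17}{16}-\frac q2$ for $s\ge\frac14$. The lower bound for $I''$ becomes affine in $q$. By \eqref{n1} it is nonnegative at $q=0$ and at $q=1$.

\subsection{The range $0\le v\le v_1$}
Now let the parameter $s\ge0$ be defined by $A=1+8s+39s^2-34s^3$. Choose
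\begin{gather*}
r=1,\qquad\Psi=5,\qquad1/\chi=1+\tfrac12s+\tfrac54s^3,\qquad\kappa=1-s,\\
\mu=4\kappa+\varphi/A,\qquad\text{where }\varphi=4\int_0^sA\,ds .
\end{gather*}
Then $\tilde H=4\kappa$ and $d=-\varphi/A$. We stop at the root $s_1=0.6001\ldots$ of $5+\varphi=4A\kappa$, which defines $v_1$. Put
\[
\zeta=(1-4s^2)_+,\quad\zeta_1=\zeta(1+5s+12s^2),\quad k=-\zeta(\theta+2sf\sigma),\quad\tilde k=\zeta_1f\sigma,
\]
and $p=P-Z$. With a subscript $s$ for $d/ds$, we find $G=\gamma f^2$ and
\begin{gather*}
\Lambda a_1=\chi\varphi f+\zeta_1(2f-1),\qquad a_2=\alpha_2f\sigma,\qquad a_3=\alpha_3c,\qquad a_4=\alpha_4fc,\\
\alpha_2=\frac{(\zeta_1)_s}{\chi A_s},\qquad\alpha_3=\frac{\zeta_s}{2\chi A_s},\qquad\alpha_4=\frac{4A}{A_s}-\frac{\gamma\varphi}A,\\
\Lambda\ell_1=(2\chi\varphi\kappa-4s\zeta)fc+2s\zeta c,\qquad\Lambda\ell_2=c(x_1f+x_0),\\
\chi A_s\ell_3=2(\zeta_1-\zeta-s\zeta_s)f\sigma-\zeta_s\theta,\\
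\Lambda\ell_0=F_0+F_1(f-1)+F_2X+F_3(1-fc).
\end{gather*}
Here $x_1=\chi\varphi-2\Lambda\kappa+2\zeta_1$, $x_0=\zeta\kappa-\zeta_1\le0$, and
\begin{gather*}
F_1=2\varphi-4A\kappa-4\chi(1+5s)+4\Lambda+(4+8s)\zeta,\qquad F_2=\varphi-\zeta(4s-s^2),\\
F_3=12s\zeta-6\chi\varphi\kappa+6\Lambda(1-\kappa^2),\qquad F_0=5(1-\zeta)+F_1-F_2-F_3 .
\end{gather*}
Define
\begin{gather*}
k_1=2\chi\varphi\kappa-2s\zeta,\qquad k_2=\max\Big\{|x_1|,\ \Big|x_1+x_0-\frac{k_1(\chi\varphi+\zeta_1)}{4\Lambda}\Big|\Big\},\\
k_3=\frac\Lambda{2.4\gamma}\Big(\frac{2\zeta_1-2\zeta-(1+2s)\zeta_s}{\chi A_s}+\frac{k_2|\alpha_2|}{2.6\Lambda}\Big)^2 .
\end{gather*}

\begin{lem}\label{num2}
On $[0,s_1]$ we have $\Lambda\ge1$, $F_1,F_2,F_3\ge0$, $\chi\varphi\kappa\ge2s\zeta$, and
\begin{gather}
\chi\varphi+1.09\zeta_1\le1.26\Lambda,\qquad\alpha_2^2\le6.4\gamma,\qquad\alpha_3^2\le\gamma/20,\qquad\alpha_4^2\le5.5\gamma,\label{n5}\\
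F_0\ge\frac{k_1^2}{8\Lambda}+\frac{k_2^2}{5.2\Lambda}+\frac{(k_3-F_1-F_2)_+^2}{4k_3}.\label{n6}
\end{gather}
The last term is read as $0$ when $k_3=0$.
\end{lem}

\begin{proof}
We argue as in Lemma \ref{num1}, separately on the two sides of $s=\frac12$. The sides of \eqref{n6}, divided by $s^2$, are as follows.
\[
\begin{array}{c|ccccccccc}
s&0&0.05&0.1&0.15&0.2&0.3&0.4&0.5&s_1\\\hline
\text{left}&21&18.3&16.1&14.3&12.8&10.8&10.2&11.2&12.3\\
\text{right}&16.4&13.6&12.3&10.8&9.2&6.8&5.2&4.1&3.3
\end{array}
\]
The margins exceed $3$, and the interpolation errors are below $2$.

The functions $F_1,F_2,F_3$ begin as $42s^2$, $17s^2$, $24s^2$ and stay above $10s^2$. In \eqref{n5}, the ratio $\alpha_2^2/\gamma$ decreases from $6.25$ at $s=0$ to zero, then increases to $5.8$ at $s=\frac12$, and vanishes afterwards. The ratios $(\chi\varphi+1.09\zeta_1)/\Lambda$, $\alpha_3^2/\gamma$ and $\alpha_4^2/\gamma$ are at most $1.2$, $0.035$ and $4.9$ at the nodes, which leaves room for interpolation. The two remaining inequalities follow by expanding.
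\end{proof}

By \eqref{th} and \eqref{n5}, $ca_1^2\le\frac85f^2$. The left side of \eqref{Hp} is at most
\[
\frac{0.89c^2+0.02+1.6X}{1+X}\le0.91 .
\]
Next, $0\le\Lambda\ell_1\le k_1fc$, $\Lambda|\ell|\le k_2fc$ and $a_2^2\le0.4LG$. Minimize \eqref{Zp} first in $u$ and then in $g_Z$. Using $fc\le1$ and $f-1\ge X$, we get
\[
\Lambda I''\ge F_0-\frac{k_1^2}{8\Lambda}-\frac{k_2^2}{5.2\Lambda}+(F_1+F_2)X-k_3X(1-X).
\]
This is nonnegative by \eqref{n6}.

\subsection{The range $v\ge v_1$}\label{third}
Here $Y_0=0$ and $\gamma=2$. Let $b$ increase linearly from $0$ to $\frac12$ on $[v_1,v_2]$, where $v_2=v_1+\frac15$, and equal $\frac12$ afterwards. Take $\Psi=5r$. With $\psi=r\Psi/A$ and $h_0=r\mu$, determine $\mu$ by
\[
r\dot\mu=-(n_0+b\psi),\qquad n_0=(h_0-\psi)/2 .
\]
At $v_1$ we have $\psi=0.4000\ldots$ and $h_0=2.7990\ldots$. Since $\dot\psi=(2b-1)\psi$ and $\dot h_0=(2b-1)n_0$, the quantities $n=-d=(n_0f+b\psi(f-1))/N$ and $h=h_0-n$ satisfy
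\begin{equation}\label{rng}
\psi\le0.401,\qquad0.6\le n\le n_0\le1.2,\qquad h\ge\max\{1.52,\ 2.67-n\}.
\end{equation}
Also
\[
\cB_R=\frac{Af}{rN}(1-2b)\big[n_0(f-c)-\psi(f-1)\big]\ge0 .
\]
For $v\ge v_2$ we have $\cB_R=0$, and $\cA,\cB$, as functions of $(\rho,a)$, do not depend on $R$.

It remains to bound $(I-\cB_R)/\Lambda$. We have $NM\ge2f^2$, $b(f'+2f\sigma)\le2f\sigma$ and
\[
\beta_1=\frac{bff'}N\big[(n_0+b\psi)c-(1+b)\psi\big],\qquad-0.61\le\frac{\beta_1+b\sigma\beta_2}{f\sigma}\le2.6c .
\]
Differentiating gives $fc|\dot n|\le0.47+3(1-c^2)$ and $|\partial_\theta\beta_1|\le1.4c+2.8X(1+c)$. Hence
\[
|a_4|\le2.37+8.1X-4.4X^2\le3f^{3/2}.
\]

Consider first the terms in $(P',\bj,g')$. Those not involving $g'$ are at least $1.35f(|P'|^2+c|\bj|^2)$. Absorbing the cross terms with $g'$ costs at most $(\frac53f^2+\frac14f)|g'|^2$, which is less than $2f^2|g'|^2$.

In the remaining terms, minimizing in $g_Z$ costs at most $XP_Z^2+0.3c\bK^2$. What is left is at least $f(cQ_0+XQ_1)$, where
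\begin{align*}
Q_0&=\psi(h-4.8)+hn+h^2+2P_Z^2-4P_Z-4h\bK+5.7\bK^2+2n\bK P_Z,\\
Q_1&=\psi(h-4.8)+6+P_Z^2-4P_Z\ge0.6 .
\end{align*}
The minimum of $Q_0$ is $q_0-\psi(4.8-h)$, with
\[
q_0=hn+\frac{17}{57}h^2-\frac{(2-2hn/5.7)^2}{2-n^2/5.7}.
\]
This minimum increases with $h$. Under \eqref{rng} it is smallest at $(n,h)=(1.15,1.52)$, where it exceeds $0.03$. This completes the proof of Proposition \ref{key}.

We record two further facts. Put
\[
\mathcal N=f\big(1+|P|^2+c|\bS|^2+f|g|^2\big).
\]
On this last range we have shown the strict bound $I\ge c_0\Lambda\mathcal N$. Moreover $q_0\ge0.12$ whenever $0\le n\le1.2$ and $h\ge2.67-n$. So the restriction $n\ge0.6$ is not needed when $\psi\le1/30$.

\section{Existence of the level-set function}\label{exist}

\subsection{Regularization}
Fix $\varepsilon>0$. We modify the flux so that the equation for $U$ becomes uniformly elliptic, while keeping $I\ge-C\varepsilon w$.

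On a bounded range of $v$, Proposition \ref{key} gives $I+\varepsilon w\ge c_\varepsilon\Lambda\mathcal N$. So changes that are small multiples of $\Lambda\mathcal N$ are harmless there. In particular, we may smooth the corners in $v$, because $I$ is affine in the derivatives that jump.

\smallskip
\noindent\textbf{Step 1: large gradients.} Starting where $Rr$ reaches a large fixed value, lower $b$ from $\frac12$ to $\frac25$ at rate at most $\frac1{10}$. Keep it there until $\psi\le\frac1{30}$, and then lower it to $0$ at the same rate. Throughout, take $\gamma=2$, $\dot\Psi=b\Psi$ and $\dot\mu=-b\mu$.

The flux remains independent of $R$ there, so $\cB_R=0$. The estimates of Section \ref{third} apply with $n_0=b(h_0-\psi)$, and give $I\ge c_0\Lambda\mathcal N$. For large gradients, $r$, $\mu$ and $\Psi$ are now constant.

\smallskip
\noindent\textbf{Step 2: small gradients.} Add to $\mu$ the function
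\[
\mu_1=\frac{M_1\sqrt{A_0}}{\sqrt A+\sqrt{A_0}},
\]
cut off on $-2\le v\le-1$. Here $M_1$ is a large absolute constant and $A_0$ is small.

For $v\le-2$ this raises $\tilde H$ by at least $\mu_1/2$. Since $\Psi>4$, it raises $I$ by at least $2\mu_1w-Cr\mu_1\Lambda\mathcal N$. On this range $\Lambda\le\chi$, and Proposition \ref{key} gives both $I\ge0$ and $I\ge c_1\Lambda\mathcal N-C\Lambda f$ with $c_1>0$. Also $r\mu_1\to0$ uniformly as $A_0\to0$. So the loss is absorbed by $2\mu_1w$ where $r$ is small, and by $\varepsilon w$ elsewhere.

For $A\ll A_0$, the term $\chi f(\Psi\tilde H-24)$ is at least $M_1w$. It dominates all other terms of degree zero or one. The quantities $d$, $\lambda$ and $\tilde k/(A\chi)$ tend to zero with their derivatives. The quadratic part therefore tends to
\[
\Lambda\big(2f|P|^2+b(f'+2f\sigma)\la P,g\ra+NM|g|^2+fc|\bS|^2\big).
\]
This is uniformly definite for $\gamma=1$ and all $b\in[0,\frac12]$. So on a unit interval of very negative $v$ we can switch off $Y_0$, $b$, $\dot\mu$ and $\dot\Psi$, and set $\gamma=1$. We call the values of $v$ below this interval the \emph{final range}.

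\smallskip
\noindent\textbf{Step 3: characteristic directions.} In $w$ and $\cA$, but not in $Y_0$, replace $f$ by $F=f+\varepsilon'\sqrt{1+t^2}$. The main new term in $I$ is
\begin{equation}\label{new}
\varepsilon'\Lambda F\Big[c^{-1/2}\big(|P-2Z|^2+2-6c\big)+c^{1/2}|\bS|^2\Big].
\end{equation}
Even without its last summand, this is at least $-C\varepsilon'\Lambda f$. The coefficients $d,\beta_1,\beta_2,a_4$ change by $O(\varepsilon')$, and that of $\Lambda\la P,g\ra$ changes by $O(\varepsilon'f)$. So all other changes are $O(\varepsilon'\Lambda\mathcal N)+O(\varepsilon'w)$, which is harmless for small $\varepsilon'$.

In the final range, deform $F$ slowly into $\sqrt{1+t^2}$ through convex combinations. The Wronskian of $f$ and $\sqrt{1+t^2}$ is $O(1/f)$. So the new quadratic terms are small multiples of $\Lambda(f|P||g|+f^2|g|^2)$, and they are absorbed.

\smallskip
\noindent\textbf{Step 4: small radii.} Add the constant $\varepsilon$ to $\Psi$ and $\cB$, at every $R$. After scaling to $R=1$, this adds $\varepsilon R^{-1}\tilde Hw$ to $I$. For $v\le v_2$ we have $\tilde H\ge1$ and $|\cB_R|\le Cw$. For larger $v$ we have $\tilde H>0$ and $\cB_R=0$.

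Hence, when $R$ is small enough, the inequality holds for every $\vartheta\in[0,1]$. We choose a smooth positive function $R(U)$ that equals $(5U)^{1/5}$ until $R$ is that small, and is eventually constant as $U$ decreases.

\smallskip
Using the \emph{unmodified} profile of Section \ref{pos}, define
\[
\mathsf G(H,a)=\sup_v\big[\Psi+(\mu-H)Af(ra)\big].
\]
The function $\Psi+(\mu-4)\cA$ equals $5$ at $v=0$. It is at most $5-c_1v^2$ near $v=0$, and at most $5-c_1(1+\cA)$ away from $v=0$. This gives \eqref{Gexp}. Letting $v\to-\infty$ shows that $\mathsf G>4$.

Step 1 only affects values of $v$ at which $\cB-3\cA<0$, and the other changes are small. So at $R=1$ the modified flux satisfies
\begin{equation}\label{bdry}
\cB-\cA H\le\mathsf G(H,a)+C\varepsilon(1+|a|)\qquad\text{for }H\ge3 .
\end{equation}

\subsection{The Dirichlet problem}
Consider the equation
\begin{equation}\label{pde}
\dive\Big(\cA\nu+\frac\Gamma wV\Big)+\mathcal K\,\frac{c\,\cA}{F}\,(H-\tilde H)=\Psi-\frac{2a\tilde k}w\quad\text{in }\Omega,
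\end{equation}
with $U=\frac15$ on $\partial\Omega$. Here $\mathcal K(v)\ge0$ is a large constant outside the final range, and is cut off to zero inside it.

\begin{prop}\label{sol}
Problem \eqref{pde} has a solution $U\in C^2(\overline\Omega)$ with $U\le\frac15$ and with nonzero gradient on $\partial\Omega$.
\end{prop}

\begin{proof}
Let $\xi=(\nabla_HU,TU)$ and $\mathcal X=\cA\nu+\Gamma V/w$. Take $R=1$ for simplicity. For variations of $\xi$ in the span of $\nu$ and $T$,
\[
\la d\mathcal X,d\xi\ra=\rho^2(d\Gamma\,da-d\cA\,dw).
\]
This is $\rho^2$ times the form $\mathcal G$, which is positive definite. On the orthogonal complement, $d\mathcal X$ is multiplication by $A(F-tF')/\rho>0$. By Step 3, these bounds do not degenerate as $\rho/|\xi|\to0$. The term with $\mathcal K$ is degenerate elliptic, and its coefficients are Lipschitz across $\rho=0$ because of the factor $c$.

After multiplication by $|\xi|/A$, the equation is therefore uniformly elliptic with locally Lipschitz coefficients. For small $\xi$, the field $\mathcal X$ is linear in $\xi$, and the equation reads $\dive\mathcal X=\Psi>0$. For large $\xi$, the coefficients do not depend on $U$. The leading ones are then homogeneous of degree zero in $\xi$, and the lower order term is a sum of homogeneous terms of degree at most one.

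So the natural structure conditions of Ladyzhenskaya and Ural'tseva hold, with a lower order term of linear growth. The estimates for $\sup|U|$, for the gradient and for its H\"older norm in \cite[Chapters 10 and 13--15]{GT} apply, uniformly under mollification of the coefficients. The Leray--Schauder theorem gives a solution with H\"older continuous second derivatives up to the boundary. Since $\Psi>0$ at $\xi=0$, there is no interior maximum. Hopf's lemma gives the last assertion.
\end{proof}

\begin{lem}\label{res}
Let $\tilde U$ be smooth and $C^2$-close to $U$, and let $\mathcal R$ be its residual in the normalized equation. Where $\rho>0$, the flux of $\tilde U$ satisfies
\[
\dive\Phi\ge24-C\varepsilon-C_\varepsilon\mathcal R^2/\rho,\qquad|\Phi|\le C_\varepsilon/\rho .
\]
\end{lem}

\begin{proof}
Scale to $R=1$, and write $S=\tilde S+\delta\,Z\otimes Z$, so that $\operatorname{tr}\tilde S=\tilde H$. Note that
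\[
w\dive\mathcal X=w\,\nu\cA+V\Gamma+\cA(w-aw_a)H .
\]
If $\mathcal R=0$, then \eqref{divPhi}, \eqref{Y0} and \eqref{pde} show that $w(\dive\Phi-24)$ is the modified $I$, evaluated at $\tilde S$, plus
\[
\cA(w-aw_a)\big(|S|^2-|\tilde S|^2-\delta(\tilde H-\mu)\big)-\zeta r^2cK\delta+\mathcal KAwc\,\delta^2 .
\]

Outside the final range, $w-aw_a=\chi(c+\varepsilon'\sqrt c)$. For large $\mathcal K$, the terms carrying the factor $c$ are absorbed by the last term and a small multiple of $\Lambda\mathcal N$. The terms carrying $\varepsilon'$, together with the unused summand of \eqref{new}, are at least $\varepsilon'\Lambda F\sqrt c\,(r^2\delta^2/8-C)$, because $|S|^2\ge H^2/3$. In the final range $\tilde H=\mu$ and $\zeta=0$, so the display only replaces $|\tilde S|^2$ by $|S|^2$ and adds a nonnegative term.

In all cases,
\[
\dive\Phi\ge24-C\varepsilon+c_\varepsilon A\rho\,\delta^2/|\xi| .
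\]
A nonzero residual adds $-\delta\mathcal RA/|\xi|$. Since $A/|\xi|$ is bounded, Young's inequality gives the first assertion. The second follows from the definition of $\Phi$, using $\Gamma Da-\cA Dw=-\cA w_vDv$ and $\cA-a\Gamma/w=A(F-tF')$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

We need one fact about the characteristic set of $\Sigma=\partial\Omega$. At a characteristic point, \eqref{br} shows that the tangential derivative of $\nabla_HU$ has an invertible antisymmetric part. So this derivative has rank at least two. Hence the characteristic set lies in finitely many $C^1$ submanifolds of codimension two in $\Sigma$. Moreover $\rho^{-3/2}$ is integrable on $\Sigma$, with a bound that is uniform under small $C^2$ perturbations of $U$.

\subsection{The volume inequality}

\begin{proof}[Proof of Theorem \ref{vol}]
Let $U_\epsilon$ be smooth and $\epsilon$-close to $U$ in $C^2(\overline\Omega)$. For $o\in\mathbb R^4$ with $|o|\le\epsilon$, put $\tilde U=U_\epsilon+\la o,z\ra$. Then $\nabla_H\tilde U=\nabla_HU_\epsilon+o$.

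By Sard's theorem and by averaging over $o$, we can choose $o$ so that $\nabla_H\tilde U$ vanishes transversally, hence on a curve, and $\int_\Omega\rho^{-1}\le C/\epsilon$. Since $|\Phi|\le C_\varepsilon/\rho$, the flux through thin tubes around this curve tends to zero. Also $|\mathcal R|\le C_\varepsilon\epsilon$. The divergence theorem and Lemma \ref{res} show that the flux of $\Phi$ through $\Sigma$ is at least
\[
(24-C\varepsilon)|\Omega|-C_\varepsilon\epsilon .
\]

Let $\epsilon\to0$. By uniform integrability, the boundary flux tends to that of $U$. Now $\Sigma$ is a level set of $U$, with $R=1$, so this flux equals $\int_\Sigma(\cB-\cA H)\,d\mathcal P$. Apply \eqref{bdry}, note that $|a|\,d\mathcal P$ is a finite measure, and let $\varepsilon\to0$.
\end{proof}

\subsection{The Alexandrov theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z^\top$ be the horizontal tangent part of the horizontal vector with components $z$. Then
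\[
\Div(z^\top+2\tau V)=5-H\big(\la z,\nu\ra+2a\tau\big).
\]
The bracket is the normal speed of the dilation field, so its integral is $6|\Omega|$. Tangent fields of size $O(1/\rho)$ produce no boundary term at the characteristic set. This gives the Minkowski formula
\[
5\mathcal P(\Sigma)=6H|\Omega| .
\]
Thus $H>0$, and after a dilation $H=4$. Then $24|\Omega|=5\mathcal P(\Sigma)$, so equality holds in Theorem \ref{vol}.

Deform $\Sigma$ with velocity $\phi\nu$, where $\phi$ is smooth and supported away from the characteristic set. The first variations of volume, perimeter and $H$ are $\int\phi\,d\mathcal P$, $4\int\phi\,d\mathcal P$ and $-(\Delta+Q)\phi$. By Theorem \ref{vol} and \eqref{Gexp},
\[
\int_\Sigma\big(f(a)(\Delta+Q)\phi-4\phi\big)\,d\mathcal P=0 .
\]
Hence $(\Delta+Q)f(a)=4$.

Put $\theta=\arctan a$, $p=D\theta-Z$, $\mathcal E=S-\mathrm{Id}-Z\otimes Z$ and $Y=2(W-Z)=-\mathcal EZ$. By \eqref{i4}, $(\Delta+Q)a=0$. The equation for $f(a)$ therefore becomes
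\begin{equation}\label{EL}
2|p|^2+c|\mathcal E|^2-2cY_Z=0 .
\end{equation}
By \eqref{i1}, $\Div Y=0$. So for every smooth $k(\theta)$ whose derivative is nonnegative and compactly supported in $(-\frac\pi2,\frac\pi2)$,
\[
\int_\Sigma k'(\theta)\big(Y_Z+\la Y,p\ra\big)\,d\mathcal P=0 .
\]
Inserting \eqref{EL} gives
\[
\int_\Sigma\frac{k'(\theta)}c\Big(2|p|^2+c|\mathcal E|^2+2c\la Y,p\ra\Big)\,d\mathcal P=0 .
\]
Since $|Y|\le|\mathcal E|$ and $c\le1$, the bracket is positive definite. Hence $p=0$ and $\mathcal E=0$ away from the characteristic set.

It follows that the centre map $z-c\nu+\sigma Z$ has zero derivative in all horizontal tangent directions. By the proposition in \cite[Section 2.4]{CKL1}, a closed connected embedded $C^2$ hypersurface of $\HH^n$, $n\ge2$, with this property and with $D\theta=Z$ is a left translate of the unit Pansu sphere.
\end{proof}

\end{document}
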